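\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.9cm]{geometry}
\newtheorem{itheorem}{Theorem}
\renewcommand{\theitheorem}{\Alph{itheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}
\newcommand{\red}{\mathfrak r}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Res}{\operatorname{Res}}
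\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\CC}{\operatorname{CC}}
\newcommand{\mmod}{\operatorname{-mod}}

\begin{document}
\begin{center}
{\large\bf A Beilinson--Bernstein theorem for quantized quiver varieties}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

{\small
\begin{quote}
\noindent{\em Abstract.}
We prove a sharp localization theorem for the integral quantizations of Nakajima quiver varieties, for every symmetric Kac--Moody algebra. At a dominant parameter the functor of global sections is exact, and it is an equivalence precisely when one explicit inequality holds at each vertex. At all dominant parameters, including the singular ones, the finite dimensional simple modules are counted by a tensor product multiplicity. Both results come from an analogue of the Weyl dimension formula, which turns a Riemann--Roch number into a Segre number.
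\end{quote}}
\bigskip

Fix a Kac--Moody algebra $\fg$ whose Cartan matrix is symmetric, a dominant weight $\la$, and a weight $\xi$ of the simple module $V_\la$. The quiver variety $\fM=\fM^\la_\xi$ has a quantization $\cA_\mu$ for each integral weight $\mu$. It gives rise to two categories:
\begin{itemize}
\item The category of sheaves of $\cA_\mu$-modules does not depend on $\mu$. Webster \cite{W} constructed a categorical $\fg$-action on these categories. He used it to show that the simple {\bf core modules} $\cL_b$ are indexed by the canonical basis vectors $b$ of weight $\xi$ in $V_\la$.
\item The category of modules over the algebra $A_\mu$ of global sections does depend on $\mu$. Among these algebras are the parabolic W-algebras of type A and spherical symplectic reflection algebras.
\end{itemize}
The two are related by the sections functor $\Gamma_\mu$, which is an equivalence once $\mu$ is sufficiently positive \cite{BPW}. For the cotangent bundle of a flag variety one knows much more. The theorem of Beilinson and Bernstein \cite{BB} says exactly which parameters give an equivalence, and Weyl's formula gives the dimensions of the finite dimensional modules. We prove analogues of these results for all quivers without loops. Put
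\[m_i=(\mu,\al_i),\qquad \ell_i=\max\{l\geq 0\mid \xi+l\al_i\text{ is a weight of }V_\la\},\]
and call $\mu$ a {\bf dominant parameter} if $\mu$ and $\mu+\xi$ are both dominant weights. This is automatic if $m_i\ge \ell_i$ for all $i$, since $\ell_i\geq -(\xi,\al_i)$.

\begin{itheorem}\label{A}
\begin{enumerate}
\item If $\mu$ is a dominant parameter, then $\Gamma_\mu$ is exact.
\item If $m_i\geq \ell_i$ for all $i$, then $\Gamma_\mu\colon\cA_\mu\mmod\to A_\mu\mmod$ is an equivalence.
\item Suppose $m_i<\ell_i$ for some $i$. If $\mu$ is a dominant parameter, or if $\xi\pm\al_i$ are both weights of $V_\la$, then $\Gamma_\mu$ is not an equivalence.
\end{enumerate}
\end{itheorem}

So the inequalities $m_i\geq\ell_i$ are necessary and sufficient among dominant parameters. When all $\xi\pm\al_i$ are weights, they are necessary and sufficient among all integral parameters. For dominant $\xi$, this last hypothesis only asks that each $\ell_i$ be positive.

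When localization fails, we can say which core modules are lost.

\begin{itheorem}\label{B}
Let $\mu$ be a dominant parameter. Then $\Gamma_\mu(\cL_b)\neq0$ if and only if $\ep_i(b)\leq m_i$ for all $i$. The non-zero modules $\Gamma_\mu(\cL_b)$ list the finite dimensional simple $A_\mu$-modules without repetition. Their number is the multiplicity of $V_{\mu+\xi}$ in $V_\la\otimes V_\mu$.
\end{itheorem}

\begin{itheorem}\label{C}
Let $\mu$ be a dominant parameter, and $\cL$ a core module with characteristic cycle $\sum a_Z[Z]$. If $\cV_i$ are the tautological bundles, then
\[\dim\Gamma_\mu(\cL)=\sum_Z a_Z\int_Z\prod_i c(\cV_i)^{-m_i}.\]
The integral over $Z$ is the degree of an explicit affine cone if $\ep_i(Z)\leq m_i$ for all $i$, and it is zero otherwise.
\end{itheorem}

Localization theorems with explicit bounds were proved for Hilbert schemes by Gordon and Stafford \cite{GS} and Kashiwara and Rouquier \cite{KR}, and for hypertoric varieties by Bellamy and Kuwabara \cite{BK}. Bezrukavnikov and Losev \cite{BL} conjectured the exact locus for quivers of finite and affine type. Losev \cite{Lo2} extended the conjecture to all conical symplectic resolutions, and proved it for quivers of finite and affine type A. His proof uses a Hamiltonian torus action with finitely many fixed points, which most quiver varieties lack.

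In the language of these conjectures, the inequality $m_i\geq\ell_i$ puts the parameter beyond the singular hyperplanes parallel to the wall of $\al_i$. Thus, when every simple root gives a wall, Theorem \ref{A} proves their difficult direction for integral parameters and Nakajima's stability condition, in finite, affine and wild type. We do not settle the conjectures for non-integral parameters or other stability conditions; see Section \ref{nonint}.

Exactness follows quickly from a criterion of McGerty and Nevins \cite{MN}. The real problem is to show that a non-zero sheaf has a section. The algebraic index theorem computes an Euler characteristic as the integral of $e^\kappa\hat A$, with $\kappa$ the period, over a characteristic cycle, but this integral has no visible sign. Our main tool, Theorem \ref{key}, rewrites it as a Segre number of globally generated bundles. It does so on every fiber of the map to the affine quotient, which lets us treat all modules and not only core modules.

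The rewriting is the substitution $t=1-e^{-x}$ in an iterated residue. Related ideas appear in the exceptional Riemann--Roch theorem of Berget, Eur, Spink and Tseng \cite{BEST} and in the Virasoro constraints of Bojko, Lim and Moreira \cite{BLM}. Our analysis of the fibers adapts a dimension count of Crawley-Boevey \cite{CB2}, the inductions of Nakajima \cite{N98} and Bozec \cite{Bo}, and a flag correspondence of Negu\c{t} \cite{Ne}.

\subsection*{Notation}
Let $Q$ be the Dynkin graph of $\fg$ with an acyclic orientation. We identify dimension vectors with elements of the root lattice, and write
\[v=\la-\xi=\sum v_i\al_i,\qquad w_i=(\la,\al_i),\qquad \xi_i=(\xi,\al_i),\qquad p(\ga)=1-\tfrac12(\ga,\ga).\]
Fix $\rho$ with $(\rho,\al_i)=1$ for all $i$. Homology has complex coefficients.

\section{Quiver varieties}\label{sec1}

Let $V$ and $W$ be graded vector spaces of dimensions $v$ and $w$. The group $G=\prod GL(V_i)$ acts on
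\[E=\bigoplus_{i\to j}\Hom(V_i,V_j)\oplus\bigoplus_i\Hom(V_i,W_i).\]
A point of $T^*E$ is a representation of the doubled quiver on $V$, with {\bf outgoing maps} $V_i\to W_i$ and {\bf incoming maps} $W_i\to V_i$. It is {\bf stable} if no non-zero subrepresentation is killed by the outgoing maps. With $\phi$ the moment map, we have a projective morphism
\[\pi\colon \fM=\phi^{-1}(0)^s/G\longrightarrow \fN=\phi^{-1}(0)/\!\!/G.\]
The variety $\fM$ is symplectic of dimension $2n$, where $n=(\la,v)-\frac12(v,v)$. The {\bf core} $\pi^{-1}(0)$ consists of the points where $V$ is nilpotent and the incoming maps vanish. These definitions also make sense for quivers with loops, as do the next two.

For a point $V$ of a core, let $V^{(j)}$ be the subrepresentation generated by the $V_k$ with $k\neq j$, and let $\ep_j(V)=\dim V/V^{(j)}$. If $V\neq0$, then some $\ep_j(V)$ is positive. We write $\ep_j(Z)$ for the generic value on an irreducible subvariety $Z$.

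Composing the outgoing maps with all paths of length less than $\dim V$ embeds every point $V$ of a core in a fixed graded vector space $\Omega$. The arrows and outgoing maps of $V$ are restrictions of fixed linear maps on $\Omega$. Thus {\em a point of the core is determined by the subspace $V\subset\Omega$}, and on the core $\cV_i$ is a subbundle of the trivial bundle $\Omega_i$.

For our loop-free quiver, $\fM^\la_\xi$ is non-empty exactly when $\xi$ is a weight of $V_\la$, and the core has pure dimension $n$ \cite{N98}. Its components correspond to the elements of weight $\xi$ in the crystal of $V_\la$, compatibly with the functions $\ep_i$ \cite{Sa}.

Loops enter through the other fibers of $\pi$. A point $y\in\fN$ is a semisimple framed module $S_\infty\oplus\bigoplus_{j\in J}S_j^{\oplus k_j}$ over the preprojective algebra. Here $S_\infty$ carries the framing, the $S_j$ are distinct unframed simples, and $k_j>0$. Let $\ga_\infty$ and $\ga_j$ be their dimension vectors, and put
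\[\xi_\infty=\la-\ga_\infty,\qquad e_y=(\la,\ga_\infty)-\tfrac12(\ga_\infty,\ga_\infty)+\sum_{j}p(\ga_j),\qquad d_y=n-e_y.\]
The dimension vectors and multiplicities divide $\fN$ into finitely many strata, and the stratum of $y$ has dimension $2e_y$ \cite{CB1}. Call $j$ {\bf real} if $p(\ga_j)=0$, and {\bf imaginary} otherwise. If $j$ is real, then $S_j$ is the one-dimensional module at a vertex $i$ of $Q$ \cite{CB1}, and we identify $j$ with $i$.

The {\bf local quiver} at $y$ has vertex set $J$, with $p(\ga_j)$ loops at $j$, with $-(\ga_j,\ga_{j'})$ edges between $j\ne j'$, and with framing spaces $\hat W_j$ of dimension $(\xi_\infty,\ga_j)$. Let $L(u)$ be its core for the dimension vector $u$, with tautological bundles $\cU_j$.

\begin{proposition}[{\cite[\S3]{N01}, \cite[\S4]{CB2}, \cite[\S3]{BC}}]\label{slice}
There is an isomorphism $\pi^{-1}(y)\cong L(k)$, under which $\cV_i\cong (S_\infty)_i\oplus\bigoplus_j\cU_j\otimes (S_j)_i$.
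\end{proposition}

If $U\in L(k)$ has $\ep_i(U)=l$ at a real vertex $i$, then $U^{(i)}$ lies in a fiber of $\fM^\la_{\xi+l\al_i}$, by the same proposition. Hence
\begin{equation}\label{epsbound}
\ep_i(U)\leq \ell_i\qquad\text{for all }U\in L(k)\text{ and all real }i.
\end{equation}

\section{Quantizations and their sections}

Let $D$ be the algebra of differential operators on $E$, and $\Phi\colon\operatorname{Lie}G\to D$ the action on half-densities. Put
\[c_\mu=\sum_i(m_i+\tfrac12\xi_i)\operatorname{tr}_{V_i}.\]
A finitely generated $D$-module is {\bf $\mu$-equivariant} if it has a compatible rational $G$-action with derivative $\Phi-c_\mu$. The module $P_\mu=D/D(\Phi-c_\mu)(\operatorname{Lie}G)$ represents the exact functor $M\mapsto M^G$ on such modules.

For an integral weight $\eta$, write $\det^\eta=\prod\det(V_i)^{(\eta,\al_i)}$, and let $M^\eta$ be the $\det^\eta$-isotypic part of a $G$-module $M$. If $M$ is $\mu$-equivariant, then $M\otimes\det^{-\eta}$ is $(\mu+\eta)$-equivariant, with invariants $M^\eta$.

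\begin{definition}
Let $\cA_\mu$ be the quantization of $\fM$ obtained by Hamiltonian reduction at $c_\mu$, and $\cA_\mu\mmod$ its category of good $\C^*$-equivariant modules. Let $\Gamma_\mu$ be the functor of $\C^*$-invariant sections, $A_\mu=\Gamma_\mu(\cA_\mu)$, and $A_\mu\mmod$ the category of finitely generated modules. A core module is an object of $\cA_\mu\mmod$ supported on the core.
\end{definition}

The quantization fixed in \cite{W} has $m_i=v_i-\sum_{j\to i}v_j$. We use the following standard facts \cite[\S\S4--5]{BPW}, \cite[\S2]{BL}.
\begin{itemize}
\item The Kirwan functor $\red$ identifies $\cA_\mu\mmod$ with the quotient of the category of $\mu$-equivariant modules by those with unstable singular support. It sends $P_\mu$ to $\cA_\mu$.
\item Tensoring with $\det^{-\eta}$ induces equivalences $\cL\mapsto\cL(\eta)$ from $\cA_\mu\mmod$ to $\cA_{\mu+\eta}\mmod$, which preserve characteristic cycles.
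\item For $N\gg0$, the functor $\Gamma_{\mu+N\rho}$ is an equivalence, and no good module over $\cA_{\mu+N\rho}$ has higher cohomology.
\end{itemize}
The $\C^*$-action may be the one given by the order filtration on $D$, as in \cite{W}, or by the Bernstein filtration, as in \cite{BL}. For either, $\red M=0$ if and only if $M^{N\rho}=0$ for $N\gg0$. So the category and the functor $\Gamma_\mu=\Hom(\red P_\mu,-)$ are the same for both. The results of this section hold for both.

An operator in $D^\eta$ gives a map of sheaves of vector spaces $\cL\to\cL(\eta)$, which is bijective wherever its symbol is non-zero. If $\eta$ is dominant, these symbols have no common stable zero: they include products of maximal minors of the maps from the $V_i$ to $W$ along paths. This proves:

\begin{lemma}\label{mono}
If $\eta$ is dominant and $\Gamma_{\mu+\eta}(\cL(\eta))=0$, then $\Gamma_\mu(\cL)=0$.\qed
\end{lemma}

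The next result contains Theorem \ref{A}(1).

\begin{proposition}\label{exact}
Let $\mu$ be a dominant parameter.
\begin{enumerate}
\item We have $\Gamma_\mu(\red M)=M^G$. Thus $A_\mu=P_\mu^G$, and $\Gamma_\mu$ is an exact quotient functor.
\item For each dominant $\eta$, there are $f_a\in D^\eta$ and $g_a\in D^{-\eta}$ such that $\sum g_af_a=1$ in $P_\mu$.
\item No object of $\cA_\mu\mmod$ has higher cohomology.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\nu=\mu+\xi$ and $q(\ga)=(\nu,\ga)+\frac12(\ga,\ga)$. We first show that $q(\ga)>0$ for $0<\ga\leq v$. Among the minimizers of $q$ in this range, choose $\ga$ of greatest height. If $\ga_i<v_i$, then
\[0<q(\ga+\al_i)-q(\ga)=(\nu+\ga,\al_i)+1.\]
If $\ga_i=v_i$, then $(\nu+\ga,\al_i)=m_i+w_i-(v-\ga,\al_i)\geq0$. So $\nu+\ga$ is dominant, and $2q(\ga)=(\nu,\ga)+(\nu+\ga,\ga)\geq0$.

Suppose equality holds. Then $(\nu,\al_i)=(\ga,\al_i)=0$ on the support of $\ga$. Hence
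\[0=(\nu,\ga)=(\mu,\ga)+(\la,\ga)-(v,\ga)\]
is a sum of three non-negative terms. So $w$ vanishes on the support of $\ga$, and no edge joins that support to the rest of the support of $v$. The sum of the $V_i$ with $\ga_i>0$ then destabilizes every point, which contradicts $\fM\neq\emptyset$.

The Kirwan--Ness cocharacter of an unstable point has weight $1$ on its largest destabilizing subrepresentation, and weight $0$ on a complement. Call it $\beta$, and let $\ga$ be the dimension vector of that subrepresentation. Let $s$ be half the sum of the absolute values of the weights of $\beta$ on $E$, minus the sum of its positive weights on $\operatorname{Lie}G$. By \cite[Theorems 1.1 and 1.2]{MN}, modules with unstable singular support have no invariants, provided that $c_\mu(\beta)+s\notin\Z_{\leq0}$ for all such $\beta$. (The character called $c$ there is $-c_\mu$.) In our case
\[s=\tfrac12\big((\la,\ga)-(\ga,v-\ga)\big)=\tfrac12(\xi+\ga,\ga),\qquad c_\mu(\beta)+s=q(\ga)>0.\]
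So the projective object $P_\mu$ has no non-zero maps to the kernel of $\red$, which gives (1).

Choose $f_a\in D^\eta$ whose symbols have no common stable zero. The module $P_\mu/\sum Df_a$ has unstable singular support and is generated by an invariant vector, so it vanishes. Projecting to isotypic components gives (2). Finally, (2) shows that $\cL$ is a summand, as a sheaf, of a sum of copies of $\cL(N\rho)$. This gives (3).
\end{proof}

Now we turn to Riemann--Roch. Let
\[\kappa=\sum_i(m_i+\tfrac12\xi_i)\,c_1(\cV_i^*),\qquad s(x)=e^{x/2}-e^{-x/2}.\]
Let $\hat A$ be the multiplicative class attached to $x/s(x)$, evaluated on
\begin{equation}\label{half}
\sum_{i\to j}\Hom(\cV_i,\cV_j)+\sum_i\Hom(\cV_i,W_i)-\sum_i\Hom(\cV_i,\cV_i).
\end{equation}
The tangent bundle of $\fM$ is the sum of this class and its dual, so $\hat A^2=\operatorname{Td}(\fM)$. The period of $\cA_\mu$ is $\kappa$ \cite[\S5.4]{Lo1}, \cite[\S3.4]{BPW}; our sign is the one for which tensoring modules with a line bundle adds its first Chern class.

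For $\cL\in\cA_\mu\mmod$, choose a lattice $\cL_0$, and let $\bar\cL=\cL_0/h\cL_0$, where $h$ is the deformation parameter.

\begin{theorem}[Bressler--Nest--Tsygan, Baranovsky--Ginzburg]\label{index}
If the support $\Lambda$ of $\cL$ is Lagrangian, then
\[\operatorname{ch}_\Lambda(\bar\cL)\,\hat A\,e^{-\kappa}=\CC(\cL)\qquad\text{in }H^*_\Lambda(\fM)\cong H_*^{BM}(\Lambda).\]
\end{theorem}

This consequence of the algebraic index theorem \cite{BNT} is due to Baranovsky and Ginzburg \cite{BG}; see \cite[Corollary 3.6]{MD} for an account, and \cite{Ba} for smooth supports. The index theorem shows that the left side vanishes above degree $2n$. The group $H^*_\Lambda(\fM)$ vanishes below that degree, and in degree $2n$ the Chern character is the support cycle.

\begin{lemma}\label{length}
Let $\mu$ be a dominant parameter, and let $\cL$ have Lagrangian support $\Lambda$ and characteristic cycle $\sum a_r[\Lambda_r]$. Let $y$ be a general point of a component $Y$ of $\pi(\Lambda)$, and put
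\[\chi_Y=\sum_r a_r\int_{\Lambda_r\cap\pi^{-1}(y)}e^\kappa\hat A.\]
If $\chi_Y\neq0$, then $\Gamma_\mu(\cL)\neq0$. If $\cL$ is a core module, then $\chi_Y=\dim\Gamma_\mu(\cL)$.
\end{lemma}

\begin{proof}
By Theorem \ref{index}, the homological Todd class of $\bar\cL$ is $e^\kappa\hat A\cap\CC(\cL)$. Apply Riemann--Roch \cite[Theorem 18.3]{Fu} to $\Lambda\to\pi(\Lambda)$, and compare the coefficients of $[Y]$. This shows that $\chi_Y$ is the length of $\sum(-1)^j[H^j(\bar\cL)]$ at the generic point of $Y$.

The modules $H^j=H^j(\fM;\cL_0)$ are finitely generated, and there are exact sequences
\[0\to H^j/hH^j\to H^j(\bar\cL)\to\ker(h|H^{j+1})\to0.\]
For $j>0$, Proposition \ref{exact}(3) shows that a power of $h$ kills $H^j$. So the kernel and cokernel of $h$ on $H^j$ have the same length along $Y$. Therefore $\chi_Y$ is the length of $H^0/hH^0$. This is the associated graded of $\Gamma_\mu(\cL)$, and both claims follow.
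\end{proof}

\section{Segre numbers and localization}

Fix $y\in\fN$, with the notation of Section \ref{sec1}. For each imaginary $j$, put
\[z_j=c_1(\cU_j^*)/k_j,\qquad n_j=(\mu,k_j\ga_j)+p(k_j\ga_j).\]
If $\mu$ is dominant, then $n_j\geq1$. The following identity is the heart of the paper.

\begin{theorem}\label{key}
The fiber $\pi^{-1}(y)$ has dimension at most $d_y$. For each component $Z$ of dimension $d_y$,
\begin{equation}\label{segre}
\int_Ze^\kappa\hat A=\int_Z\ \prod_{i\ \mathrm{real}}c(\cU_i)^{-m_i}\prod_{j\ \mathrm{imaginary}}(1-z_j)^{-n_j}.
\end{equation}
\end{theorem}

Its proof occupies Section \ref{proof}, which does not depend on the present section. We first draw the consequences.

\begin{lemma}\label{positive}
If $\mu$ is dominant, then the number \eqref{segre} is non-negative. It is positive if $\ep_i(Z)\leq m_i$ for all real $i$.
\end{lemma}

\begin{proof}
Let $\cU=\bigoplus_{i\text{ real}}\cU_i^{\oplus m_i}$. For an irreducible subvariety $X\subset Z$, consider the map
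\[\tau_X\colon\operatorname{Tot}(\cU|_X)\to\bigoplus_{i\text{ real}}\Omega_i^{\oplus m_i}.\]
By the definition of Segre classes, $\int_Xc(\cU)^{-1}$ is zero unless $\tau_X$ is generically finite. In that case it is the degree of $\tau_X$ times the degree of the image cone.

The series $\prod(1-z_j)^{-n_j}$ contains every monomial in the $z_j$ with a positive coefficient. Since $\det\cU_j^*$ is globally generated, each monomial cuts $Z$ in a non-negative combination of subvarieties. This proves the first claim.

For the second, let $e$ be the dimension of the image of $Z$ in the product of the Grassmannians $\Gr(k_j,\Omega_j)$, for $j$ imaginary. Then $(\sum k_jz_j)^e\cap[Z]$ is represented by a non-empty union of general fibers of this map. Let $X$ be a component of such a fiber. On $X$, the subspaces $U_j$ for imaginary $j$ are constant, and $\ep_i(X)\leq m_i$ for real $i$.

A nilpotent representation is generated by any subspace which surjects onto its top. So a general $U\in X$ is generated by these constant subspaces together with $m_i$ general vectors of each real $U_i$. Thus $\tau_X$ is injective on a dense open set, and $\int_Xc(\cU)^{-1}>0$. Hence some monomial of degree $e$ contributes positively to \eqref{segre}.
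\end{proof}

\subsection{Finite dimensional modules}
In this subsection we use the order filtration, as in \cite{W}.

\begin{proof}[Proof of Theorem \ref{C}]
For $y=0$, all vertices are real, $\cU_i=\cV_i$ and $d_y=n$. The formula follows from Lemma \ref{length} and Theorem \ref{key}. If $\ep_i(Z)\leq m_i$ for all $i$, we have just seen that $\tau_Z$ is birational onto its image. The integral is then the degree of the cone of tuples in $\bigoplus\Omega_i^{\oplus m_i}$ which lie in some $V\in Z$.

Suppose instead that $l=\ep_i(Z)>m_i$, and let $V\in Z$ be general. The points of $Z$ with the same subrepresentation $V^{(i)}$ form a Grassmannian $\Gr(l,\xi_i+2l)$, whose tautological subspace is $V_i/V_i^{(i)}$; see case (a) in Section \ref{proof}. Any $m_i$ vectors of $V_i$ span a proper subspace of $V_i/V_i^{(i)}$. Moreover, $\xi_i+l>\xi_i+m_i\geq0$. So these vectors lie in a positive dimensional family of points of the Grassmannian. Thus $\tau_Z$ is not generically finite, and the integral vanishes.
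\end{proof}

For example, let $\fM=T^*\Gr(k,N)$ with $0<2k\leq N$, and write $m=m_1$. Then $\ell_1=k$, and $\cA_\mu$ quantizes the differential operators on $\cO(m-k)$. For $m\geq k$, Theorem \ref{C} is the classical fact that $h^0(\cO(m-k))$ is the degree of the variety of $N\times m$ matrices of rank at most $k$.

\begin{proof}[Proof of Theorem \ref{B}]
We use three results of \cite[\S3]{W}. The classes of the $\cL_b$ are, up to sign, the canonical basis of $V_\la$. Their characteristic cycles are linearly independent. The functor lifting the Chevalley generator $F_i$ is convolution with a bimodule supported on the Hecke correspondence.

Call a basis vector or a component of the core {\em bad} if $\ep_i>m_i$ for some $i$. By \cite{Sa}, there are equally many of each in weight $\xi$. By Theorem \ref{C}, a core module is killed by $\Gamma_\mu$ if and only if all components of its support are bad.

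If $\ep_i(b)=l$, then $b$ occurs in $F_i^lb'$ for some basis vector $b'$ \cite{Ka}. So $\cL_b$ is a composition factor of an $l$-fold convolution, and $\ep_i\geq l$ on its support. Thus $\cL_b$ is killed if $b$ is bad. The cycles of all the killed simples are linearly independent, and lie in the span of the bad components. By counting, no other simple is killed.

Since $\Gamma_\mu$ is a quotient functor, the simple $A_\mu$-modules correspond to the simple sheaves which are not killed. The sheaf corresponding to $B$ is a quotient of $\red(P_\mu\otimes_{A_\mu}B)$. If $B$ is finite dimensional, all invariant functions of positive degree vanish on its support, so it is a core module. The last claim is the tensor product rule for crystals \cite{Ka}.
\end{proof}

\subsection{Localization}
We first prove non-vanishing for a class of holonomic modules. We then reduce the general case to this one by doubling the quiver.

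\begin{proposition}\label{holonomic}
Suppose that $m_i\geq\ell_i$ for all $i$. Let $\cL\neq0$ have support $\Lambda$, and assume that for every $y$, the intersection of $\pi(\Lambda)$ with the stratum of $y$ has dimension at most $e_y$. Then $\Gamma_\mu(\cL)\neq0$.
\end{proposition}

\begin{proof}
By Theorem \ref{key} we have $\dim\Lambda\leq n$, so $\Lambda$ is Lagrangian by Gabber's theorem. Let $y$ be a general point of a component $Y$ of $\pi(\Lambda)$. Each component of $\Lambda$ which dominates $Y$ meets $\pi^{-1}(y)$ in pure dimension $n-\dim Y\geq d_y$. This intersection is therefore a union of components $Z$ to which \eqref{segre} applies. By \eqref{epsbound} and Lemma \ref{positive}, each contributes positively to $\chi_Y$. Now apply Lemma \ref{length}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}(2)]
We use the Bernstein filtration. By Proposition \ref{exact}, it suffices to show that $\Gamma_\mu$ kills no non-zero object. Suppose that $\red M\neq0$ and $M^G=0$. Then $M^\eta\neq0$ for $\eta=N\rho$ with $N\gg0$.

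Let $P'=P_{\mu+\eta}$ and $A'=A_{\mu+\eta}$; the latter is a quotient of $D^G$. Let $\mathfrak j\subset A'$ be the two-sided ideal spanned by the image of $D^\eta D^{-\eta}$. It kills the $A'$-module $M^\eta$, because $D^{-\eta}M^\eta\subset M^G$. So $B=A'/\mathfrak j$ is non-zero.

Choose bases of $V$ and $W$. Let $\sigma$ be the anti-involution of $D$ which exchanges each matrix coordinate $x$ with $\partial/\partial x$. It preserves the Bernstein filtration, and $\sigma\Phi(a)=\Phi(a^{T})$. Hence it preserves $D^G$. It also preserves the kernel of $D^G\to A'$, since the left and right ideals generated by $(\Phi-c_{\mu+\eta})(\operatorname{Lie}G)$ have the same invariants. Thus $B$ is a left $A'\otimes A'$-module, by $(a\otimes a')\cdot b=ab\,\sigma(a')$.

Now consider the quiver $Q\sqcup Q$, with quiver variety $\fM\times\fM$, and the module
\[\mathbf M=(P'\otimes P')\otimes_{A'\otimes A'}B.\]
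It is $(\mu+\eta,\mu+\eta)$-equivariant with invariants $B$, so $\red\mathbf M\neq0$ by Proposition \ref{exact}. Twist it in the first factor to get a non-zero sheaf $\cL$ at the parameter $(\mu,\mu+\eta)$. This parameter satisfies the inequalities of Proposition \ref{holonomic}.

The space of sections of $\cL$ is $(P')^{-\eta}\otimes_{A'}B$. It is spanned by the elements $d\otimes b$ with $d\in D^{-\eta}$. These are invariant vectors of a $\mu$-equivariant module, so Proposition \ref{exact}(2) gives
\[d\otimes b=\sum_a g_af_ad\otimes b=\sum_a g_a\otimes(f_ad)\,b=0.\]
Thus $\cL$ has no sections.

On the other hand, the generator of $\mathbf M$ is killed by $d\otimes1-1\otimes\sigma(d)$ for all $d\in D^G$. So the image of the support of $\cL$ in $\fN\times\fN$ lies in the graph of an involution of $\fN$. Its intersection with the stratum of $(y,y')$ has dimension at most
\[\min(2e_y,2e_{y'})\leq e_y+e_{y'}=e_{(y,y')}.\]
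This contradicts Proposition \ref{holonomic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}(3)]
A crystal element of weight $\xi+\ell_i\al_i$ is at the top of an $i$-string which passes through the weight $\xi$. So some $b$ of weight $\xi$ has $\ep_i(b)=\ell_i$. If $\mu$ is a dominant parameter, then $\cL_b$ is killed, by Theorem \ref{B}.

If $\xi\pm\al_i$ are weights, then $\ell_i\geq1$ and $\ell_i+\xi_i\geq1$. Choose $\mu'$ with $m_i'=\ell_i-1$ and all other $m'_j$ large. Then $\mu'$ is a dominant parameter and $\mu'-\mu$ is dominant. Since $\Gamma_{\mu'}$ kills $\cL_b$, so does $\Gamma_\mu$, by Lemma \ref{mono}.
\end{proof}

\subsection{The non-integral case}\label{nonint}
The identity \eqref{segre} is polynomial in the $m_i$, so it holds for complex parameters. Positivity, however, can fail for a single component. On $\Gr(2,4)$ the integral is $(m-1)m^2(m+1)/12$, which is negative for $0<m<1$. To treat such parameters by our method, one would have to know more about characteristic cycles than their effectivity. For other stability conditions, the bundles $\cV_i^*$ need not be globally generated. We leave both cases open.

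\section{The proof of Theorem \ref{key}}\label{proof}

We work with the local quiver at $y$. Inside an inner product, a dimension vector $u$ for this quiver stands for $\sum u_j\ga_j$. Put
\[d(u)=(\xi_\infty,u)-\tfrac12(u,u)-\sum_{j:\,u_j>0}p(\ga_j),\]
so that $d(k)=d_y$. Given a vertex $j$ and $0<l\leq u_j$, let $u'$ be obtained from $u$ by lowering $u_j$ by $l$. Write $p=p(\ga_j)$ and $r=(\xi_\infty-u',\ga_j)$. Then
\begin{equation}\label{jump}
d(u)-d(u')=lr+(p-1)l^2-\begin{cases}p&\text{if }l=u_j,\\0&\text{otherwise.}\end{cases}
\end{equation}

\begin{lemma}\label{dimension}
The fibers of the map $\{U\in L(u)\mid\ep_j(U)=l\}\to L(u')$ given by $U\mapsto U^{(j)}$ have dimension at most $d(u)-d(u')$. Equality is possible only in the following cases:
\begin{enumerate}
\item[(a)] $p=0$;
\item[(b)] $p\geq1$ and $l=u_j$, and either $p=1$ or $l=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
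Fix $U'$ in the image, so $\ep_j(U')=0$. Fix also a nilpotent module $N$ of dimension $l$ supported at $j$. An extension of $N$ by $U'$ is given by a map $N\to\hat W_j$ and a map $N\to U'_t$ for each arrow $j\to t$ of the doubled quiver. These satisfy one linear equation with values in $\Hom_\C(N,U'_j)$. Its cokernel is dual to the space of module maps $U'\to N$, which is zero. The group $\Hom_\C(N,U_j')\rtimes GL_l$ acts freely on the stable extensions, as $N$ varies. So the fiber has dimension at most $lr+\delta$, where $\delta$ is the dimension of the stack of all such $N$.

If $p=0$, then $\delta=-l^2$, and we are done. Let $p\geq1$, and stratify the stack by the dimensions $t_1,t_2,\dots$ of the radical layers of $N$. Consider adding a top of dimension $t$ to a module of dimension $l'$ whose top has dimension $t'$. The count is as above, except that the cokernel now has dimension $tt'$. So the dimension of the stack grows by at most
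\[(2p-2)tl'+tt'-t^2=(p-1)\big((l'+t)^2-l'^2\big)+tt'-pt^2.\]
Since $\sum t_at_{a+1}\leq\sum t_a^2-1$, the stratum has dimension at most
\[(p-1)l^2-1-(p-1)\sum t_a^2\ \leq\ (p-1)l^2-p.\]
The last inequality is strict if $p\geq2$ and $l\geq2$. Now compare with \eqref{jump}.
\end{proof}

By induction, $\dim L(u)\leq d(u)$, which is the first claim of Theorem \ref{key}. Call a component of $L(u)$ {\bf top} if it has dimension $d(u)$.

A {\bf word} for $u$ is a sequence $(j_1,\dots,j_q)$ in which each real vertex $j$ occurs $u_j$ times, and each imaginary vertex with $u_j>0$ occurs once. Put $\beta_a=\ga_{j_a}$ if $j_a$ is real, and $\beta_a=u_{j_a}\ga_{j_a}$ otherwise.

Let $F$ be a polynomial in the Chern roots of the $\cU_j^*$, symmetric in the roots of each bundle. We specialize it to a polynomial $F_\beta(x_1,\dots,x_q)$ as follows. At a real vertex $j$, the roots become the $x_a$ with $j_a=j$. At an imaginary vertex $j=j_a$, {\em all} the roots become $x_a$. Define
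\begin{equation}\label{residue}
R_\beta(F)=\Res\ F_\beta\ \prod_a x_a^{-(\xi_\infty,\beta_a)}\prod_{a<b}(x_b-x_a)^{(\beta_a,\beta_b)}\,dx_1\cdots dx_q,
\end{equation}
where $\Res$ is the normalized integral over circles $|x_1|\ll\dots\ll|x_q|\ll1$.

\begin{lemma}\label{span}
For each top component $Z$ of $L(u)$, the functional $F\mapsto\int_ZF$ is a linear combination of the functionals $R_\beta$.
\end{lemma}

\begin{proof}
We induct on $u$; the case $u=0$ is trivial. Choose $j$ with $l=\ep_j(Z)>0$. By Lemma \ref{dimension}, we are in case (a) or (b), and $Z$ dominates a top component $Z'$ of $L(u')$. Write $\cU'_t$ for the tautological bundles on $Z'$. For a bundle $H$ with Chern roots $y_b$, let $e_H(x)=\prod(x+y_b)$.

\smallskip
{\em Case (a).} We also use descending induction on $l$, with $j$ fixed. By stability,
\[C=\Big(\hat W_j\oplus\bigoplus_{j\to t}\cU'_t\Big)\Big/\cU'_j\]
is a vector bundle on $Z'$, of rank $r+u'_j$. The arrows into $j$ induce a map $\psi\colon C\to\cU_j'$. The stable extensions of $l$ copies of the simple module at $j$ by $U'$ correspond to the $l$-dimensional subspaces $\cS\subset\ker\psi$. They form the zero locus of a section of $\Hom(\cS,\cU_j')$ on $\Gr(l,C)$.

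The localized top Chern class of this section has dimension $d(u')+l(r-l)=d(u)$. Let $\Xi$ be its pushforward to $L(u)$. Where $\ep_j(U')=0$, the map $\psi$ is onto and the section is regular. There the zero locus is a $\Gr(l,r)$-bundle, which maps injectively onto a dense subset of $Z$. Elsewhere the extension has $\ep_j>l$. So $\Xi-[Z]$ is a combination of top components with $\ep_j>l$, and it suffices to treat $\Xi$.

The pushforward formula for Grassmann bundles gives
\[\int_\Xi F=\frac1{l!}\int_{Z'}\Res\ F\,\prod_{a\neq b}(x_a-x_b)\prod_{a=1}^l\frac{e_{\cU'_j}(x_a)}{e_C(x_a)}\,dx_1\cdots dx_l,\]
where the $x_a$ are the roots of $\cS^*$, and the fractions are expanded at infinity. If $x'$ runs over the roots of $(\cU'_t)^*$, then
\[\frac{e_{\cU'_j}(x)}{e_C(x)}=x^{-(\xi_\infty,\ga_j)}\prod_t\prod_{x'}(x-x')^{(\ga_j,\ga_t)}.\]
Now apply the inductive hypothesis to $Z'$. This expresses $\int_\Xi$ through words ending in $l$ copies of $j$.

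\smallskip
{\em Case (b).} Here $\cU_j'=0$. Let $H=\hat W_j\oplus\bigoplus_{j\to t,\ t\neq j}\cU'_t$, a bundle of rank $r$. If $l=1$, the loops act by zero, so $Z$ is the image of $\PP(H)$, and the claim follows as in case (a). So let $p=1$.

A point over $U'$ is a space $N$ of dimension $l$, with commuting nilpotent operators $X,X^*$ and a map $N\to H$ which is injective on the socle. After dualizing, these are the points of the punctual Quot scheme of length $l$ quotients of $\cO_{\C^2}^{\oplus r}$. That scheme is irreducible of dimension $lr-1$ \cite{EL}. So $Z$ is the whole locus over $Z'$.

Add the datum of an invariant complete flag $N_1\subset\dots\subset N_l=N$, and build it one step at a time. The choice of $N_a$ is the choice of a line in the vector bundle
\[C_a=(H\oplus N_{a-1}\oplus N_{a-1})/N_{a-1},\]
subject to the equation $[X,X^*]=0$. Since $X$ and $X^*$ send $N_{a-1}$ to $N_{a-2}$, this equation is a section of $N_{a-2}\otimes\cO(1)$. (We set $N_0=N_{-1}=0$.) The iterated localized top Chern class has relative dimension
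\[(r-1)+(l-1)r=lr-1\]
over $Z'$. So it pushes forward to a multiple $c[Z]$. With $x_a=c_1((N_a/N_{a-1})^*)$, the projective bundle formula gives
\[c\int_ZF=\int_{Z'}\Res\ \frac{\Psi(x_1,\dots,x_l)}{\prod_{a=2}^l(x_a-x_{a-1})}\,dx_1\cdots dx_l,\qquad \Psi=\frac{F}{\prod_ae_H(x_a)}.\]
Here $\Psi$ is a symmetric Laurent polynomial with coefficients in $H^*(Z')$.

Expand $1/(x_a-x_{a-1})$ in powers of $x_{a-1}/x_a$. A monomial $x_1^{b_1}\cdots x_l^{b_l}$ of $\Psi$ contributes $1$ if $\sum b_a=-1$ and every partial sum $b_1+\dots+b_a$ is negative. Otherwise it contributes $0$. By the cycle lemma, a sequence of integers with sum $-1$ has exactly one cyclic rotation whose partial sums are all negative. Since $\Psi$ is symmetric, we obtain
\[c\int_ZF=\frac1l\int_{Z'}\Res\ \frac{F(x,\dots,x)}{e_H(x)^l}\,dx.\]
Take $F$ to be $c_1(\cU_j^*)^{lr-1}$ times the top power of an ample tautological class on $Z'$. The right side is then non-zero, so $c\neq0$. Finally,
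\[e_H(x)^{-l}=x^{-(\xi_\infty,l\ga_j)}\prod_t\prod_{x'}(x-x')^{(l\ga_j,\ga_t)}.\]
So the inductive hypothesis expresses $\int_Z$ through words ending in $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
The functionals \eqref{residue} are homogeneous, so they extend to convergent power series. By Lemma \ref{span}, it suffices to show that the two integrands in \eqref{segre} have the same value under each $R_\beta$.

By Proposition \ref{slice}, the roots of $\cV_i^*$ specialize to $x_a$ with multiplicity $(\beta_a)_i$, and to $0$ with multiplicity $(\ga_\infty)_i$. So $\kappa$ becomes $\sum_a(\mu+\frac12\xi,\beta_a)x_a$. Up to sign, the non-zero roots of \eqref{half} become $x_a$ with multiplicity $(\xi_\infty,\beta_a)$, and $x_b-x_a$ with multiplicity $-(\beta_a,\beta_b)$ for $a<b$. Since $x/s(x)$ is even,
\[R_\beta(e^\kappa\hat A)=\Res\ \prod_a e^{(\mu+\xi/2,\beta_a)x_a}\,s(x_a)^{-(\xi_\infty,\beta_a)}\prod_{a<b}s(x_b-x_a)^{(\beta_a,\beta_b)}\,dx_1\cdots dx_q.\]

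Substitute $t_a=1-e^{-x_a}$. This preserves the nesting of the small circles, and
\[s(x_a)=e^{x_a/2}\,t_a,\qquad s(x_b-x_a)=e^{(x_a+x_b)/2}(t_b-t_a),\qquad dx_a=e^{x_a}dt_a.\]
Since $\xi=\xi_\infty-\sum_b\beta_b$, the total exponent of $e^{x_a}=(1-t_a)^{-1}$ is
\[(\mu+\tfrac12\xi,\beta_a)-\tfrac12(\xi_\infty,\beta_a)+\tfrac12\sum_{b\neq a}(\beta_a,\beta_b)+1=(\mu,\beta_a)+p(\beta_a).\]
This is $m_i$ if $j_a$ is the real vertex $i$, and $n_j$ if $j_a$ is the imaginary vertex $j$. Therefore
\[R_\beta(e^\kappa\hat A)=\Res\ \prod_a(1-t_a)^{-(\mu,\beta_a)-p(\beta_a)}\,t_a^{-(\xi_\infty,\beta_a)}\prod_{a<b}(t_b-t_a)^{(\beta_a,\beta_b)}\,dt_1\cdots dt_q,\]
which is the value of $R_\beta$ on the right-hand integrand of \eqref{segre}.
\end{proof}

With this, Theorems \ref{A}, \ref{B} and \ref{C} are proved.

\end{document}
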